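\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\sD}{\mathsf D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\rmd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Superdiffusivity on the 3D Manhattan lattice]{A short proof of
$\sqrt{\log t}$ superdiffusivity on the three-dimensional randomly oriented
Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{random walk in random environment, superdiffusivity, approximate corrector}
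\subjclass[2020]{60K37, 60K50, 82C41}

\begin{document}

\begin{abstract}
Orient each axis-parallel line of $\Z^3$ by an independent fair coin, and let a
random walk follow the orientations. We prove that its mean squared displacement
is of order $t\sqrt{\log t}$, as conjectured by Ledger, T\'oth and Valk\'o. Nguyen
recently obtained this order for the Laplace transform, up to factors
$(\log\log t)^{\pm(2+\eps)}$. Our proof removes these factors and is much shorter.
It tests the resolvent equation against one explicit function, which is built by
adding dyadic scales from the coarsest to the finest.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random walk with a stationary divergence-free drift is diffusive when the drift
satisfies the $\mathcal H_{-1}$ condition \cite{KT}. For the randomly oriented
Manhattan lattice this condition holds in dimensions $d\ge4$. It fails by a
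logarithm in dimension three, which is the case considered here.

The model is defined as follows. Let $\omega=(\omega_\ell)$ be independent uniform
signs, indexed by the axis-parallel lines $\ell$ of $\Z^3$, and let $\pi$ be the law
of $\omega$. Write $\omega(x,i)$ for the sign of the line $x+\Z e_i$. Given $\omega$,
the walk $(X_t)_{t\ge0}$ starts at $0$ and, for each $i\in\{1,2,3\}$, jumps from $x$
to $x+\omega(x,i)e_i$ at rate one. With $\E$ averaging over both the walk and the
environment, put
\[
V(t):=\E|X_t|^2,\qquad D(\lambda):=\int_0^\infty e^{-\lambda t}V(t)\rmd t .
\]
Ledger, T\'oth and Valk\'o \cite{LTV} showed that, for small $\lambda$, the quantity
$\lambda^2D(\lambda)$ lies between constant multiples of $\log|\log\lambda|$ and
$|\log\lambda|$. They conjectured that $V(t)\asymp t\sqrt{\log t}$. Nguyen
\cite[Theorem~1.1]{Nguyen} proved that, for every $\eps>0$ and all
$\lambda\in(0,e^{-2})$,
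\begin{equation}\label{eq:nguyen}
C_\eps^{-1}(\log|\log\lambda|)^{-2-\eps}
\le\frac{\lambda^2D(\lambda)}{\sqrt{|\log\lambda|}}
\le C_\eps(\log|\log\lambda|)^{2+\eps}.
\end{equation}
We give a short proof of the following stronger statement.

\begin{theorem}\label{thm:main}
There is a constant $C\in(1,\infty)$ such that
\begin{equation}\label{eq:laplace}
C^{-1}\le\frac{\lambda^2D(\lambda)}{\sqrt{|\log\lambda|}}\le C
\qquad\text{for all }\lambda\in(0,e^{-2}],
\end{equation}
and
\begin{equation}\label{eq:realtime}
C^{-1}\,t\sqrt{\log t}\le\E|X_t|^2\le C\,t\sqrt{\log t}
\qquad\text{for all }t\ge e^2.
\end{equation}
\end{theorem}

\begin{remark}
Since $\log|\log\lambda|\ge\log2$ in this range, \eqref{eq:laplace} gives
\eqref{eq:nguyen} with $C_\eps=C(\log2)^{-2-\eps}$. The bounds \eqref{eq:realtime}
are the three-dimensional conjecture of \cite{LTV}.
\end{remark}

The proof of \eqref{eq:nguyen} in \cite{Nguyen} belongs to a line of work on
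truncated resolvent hierarchies. This method was developed for asymmetric exclusion
in \cite{LQSY,Yau}. It was used in \cite{CHT} for diffusion in the curl of the planar
Gaussian free field, where $\sqrt{\log t}$ superdiffusivity had been predicted in
\cite{TV}. For that diffusion, the sharp order was obtained by Chatzigeorgiou, Morfe,
Otto and Wang \cite{CMOW} through scale-by-scale homogenization, and a quenched
invariance principle was proved in \cite{ABK}. Sharp results are also available for
the critical stochastic Burgers equation \cite{CMT} and for two-dimensional asymmetric
exclusion \cite{Moulard}. For the planar Manhattan lattice, Bou-Rabee and Peres
\cite{BP} proved transience with a test function of low degree.

The paper has four further sections. Section~\ref{sec:resolvent} recalls from
\cite{LTV} the expression for $D(\lambda)$ in terms of a resolvent. In
Section~\ref{sec:corrector} we replace the signs by Gaussian variables, split these
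into independent frequency shells, and define an approximate corrector by a one-line
recursion. Each step of the recursion trades one shell of the drift for an increase
in the diffusivity. Apart from a geometrically small lattice term, the error made in
a step is the divergence of a martingale difference, so the errors add in square.
Section~\ref{sec:hardcore} returns to the signs by a Gaussian integration by parts.
Section~\ref{sec:msd} deduces both bounds in \eqref{eq:laplace} from a single
inequality and then proves \eqref{eq:realtime}.

The closest precedents for our argument are \cite{CMOW} and its continuum version by
Morfe, Otto and Wagner \cite{MOW}. From them we take the decomposition into shells,
the recursion for the effective diffusivity, and the idea of an approximate corrector
made of iterated two-scale expansions whose residual is a martingale. Those papers add
a coarser scale at each step, and they propagate a flux corrector and fourth moments
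along with the corrector. We add a finer scale at each step, as in the two-scale
ansatz of Armstrong and Vicol \cite{AV} for a deterministic flow. In this order no
flux corrector is needed, and only one quantity, the Dirichlet energy, has to be
propagated. Comparison with a model that has no hard-core constraint goes back to
\cite{LQSY} and is also used in \cite{Nguyen,BP,Moulard}; here it takes a few lines
because only one test function is involved. In contrast with \cite{Nguyen}, we need
no truncation of the generator, no operator inequalities depending on the chaos
degree, and no estimates of singular integrals. None of the results cited above is
used in the proof.

Throughout, $c$ and $C$ denote positive absolute constants that may change from line
to line, and the indices $i,j$ range over $\{1,2,3\}$.

\section{Resolvent method}\label{sec:resolvent}

Let $(\tau_x\omega)_\ell:=\omega_{\ell+x}$ and $T_iF:=F\circ\tau_{e_i}$. The $T_i$ are
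commuting unitary operators on the real Hilbert space $L^2(\pi)$. Set
\[
\nabla_i:=T_i-1,\qquad \sD_i:=\tfrac12(T_i-T_i^{-1}),\qquad
\Delta_i:=T_i+T_i^{-1}-2=-\nabla_i^*\nabla_i,\qquad \Delta:=\sum_i\Delta_i .
\]
We write $\|\nabla F\|^2:=\sum_i\|\nabla_iF\|^2$ and
$\|\nabla^2F\|^2:=\sum_{i,j}\|\nabla_i\nabla_jF\|^2$. Note that $\sD_i^*=-\sD_i$,
$\|\sD_iF\|\le\|\nabla_iF\|$ and $\|\Delta_iF\|=\|\nabla_i^2F\|$.

Put $\omega_i:=\omega(0,i)$. The environment seen from the walker, $\tau_{X_t}\omega$,
is a Markov process with bounded generator $G$. Since $T_i\omega_i=\omega_i$,
multiplication by $\omega_i$ commutes with $\sD_i$, and
\[
G=\tfrac12\Delta+\sum_i\omega_i\sD_i,\qquad
G^*=\tfrac12\Delta-\sum_i\omega_i\sD_i .
\]
In particular $G^*1=0$. Thus $\pi$ is invariant, and $X$ has stationary increments
under the averaged law. For $\lambda>0$ define
\begin{equation}\label{eq:u}
u:=(\lambda-G^*)^{-1}\omega_1,\qquad h:=\ip{u}{\omega_1}.
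\end{equation}

\begin{lemma}\label{lem:resolvent}
We have $h=\lambda\|u\|^2+\frac12\|\nabla u\|^2$ and $\lambda^2D(\lambda)=3+6h$.
\end{lemma}

\begin{proof}
The first identity follows from $h=\ip{u}{(\lambda-G^*)u}$, because $\omega_i\sD_i$ is
antisymmetric. For the second, let $X^1_t$ be the first coordinate of $X_t$. Dynkin's
formula gives
\[
\frac{\mathrm d}{\mathrm dt}\E(X^1_t)^2=1+2\,\E[X^1_t\,\omega(X_t,1)].
\]
Let $p^\omega_t$ be the transition kernel in the environment $\omega$. Reversing every
line transposes the jump rates, so
$p_t^\omega(0,x)=p_t^{-\omega}(x,0)=p_t^{-\tau_x\omega}(0,-x)$. As $-\tau_x\omega$ has
law $\pi$, it follows that
$\E[p_t^\omega(0,x)\,\omega(x,1)]=-\E[p_t^\omega(0,-x)\,\omega_1]$. Multiply by $x_1$,
sum over $x$, and use Dynkin's formula again:
\[
\E[X^1_t\,\omega(X_t,1)]=\E[X^1_t\,\omega_1]
=\int_0^t\ip{\omega_1}{e^{sG}\omega_1}\rmd s .
\]
The right side has Laplace transform $h/\lambda$. Since $V(t)=3\,\E(X^1_t)^2$ by
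symmetry, the claim follows.
\end{proof}

\section{An approximate corrector in a Gaussian environment}\label{sec:corrector}

Let $(g_\ell)$ be independent standard Gaussian variables indexed by the lines, and
let $g_i$ be the variable of the line $\Z e_i$. We use the notation
$T_i,\nabla_i,\sD_i,\Delta$ also on $L^2(g)$, the space of square-integrable
functions of $(g_\ell)$. The counterpart of $G$ is
\[
\cG:=\tfrac12\Delta+\sum_ig_i\sD_i .
\]
It will be applied only to polynomials in Gaussian variables. Our aim is to find $f$
for which $g_1+\cG f$ is small in a suitable dual norm.

\subsection{Frequency shells}

Let $H^i$ be the closed linear span of the $g_\ell$ with $\ell$ parallel to $e_i$, and
let $H:=H^1\oplus H^2\oplus H^3$. The lines parallel to $e_i$ are indexed by $\Z^2$,
so each element of $H^i$ has a Fourier transform in
$L^2([-\pi,\pi]^2,\mathrm dq/4\pi^2)$. The transform of $g_i$ is $1$. On $H^i$ the
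shift $T_i$ is the identity, the other two shifts multiply the transform by
$e^{\mathbf iq_1}$ and $e^{\mathbf iq_2}$, and $-\Delta$ multiplies it by
$4\sin^2(q_1/2)+4\sin^2(q_2/2)\asymp|q|^2$.

For $k\ge1$, let $H_k$ consist of the elements of $H$ whose three components have
transforms supported in the shell
\[
\{q:\ 2^{-k}\pi<|q|_\infty\le2^{1-k}\pi\}.
\]
The spaces $H_k$ are shift-invariant and orthogonal, hence independent. Let $b_k^i$ be
the orthogonal projection of $g_i$ onto $H_k$, and set
\[
\psi_k^i:=(-\Delta)^{-1}b_k^i\in H_k\cap H^i\quad(k\ge1),\qquad
\beta_k^i:=\sum_{m>k}b_m^i\quad(k\ge0).
\]
Thus $\beta^i_0=g_i$, and $b_k^i,\psi_k^i,\beta_k^i$ are fixed by $T_i$. The $k$th
shell has measure $3\cdot4^{-k}$, and on it $-\Delta\asymp4^{-k}$. Therefore
\begin{equation}\label{eq:sizes}
\|b_k^i\|=\sqrt3\,2^{-k},\quad \|\beta_k^i\|=2^{-k},\quad \|\psi_k^i\|\le C2^k,\quad
\gamma_k:=\ip{b_k^i}{\psi_k^i}=\|\nabla\psi_k^i\|^2\in[c,C].
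\end{equation}
The number $\gamma_k$ does not depend on $i$. The fact that it is of order one for
every $k$ is what makes dimension three critical.

Let $\cP_k$ be the linear span of the products $\xi_{m_1}\cdots\xi_{m_r}$, where
$r\ge0$, $k\le m_1<\dots<m_r$ and $\xi_m\in H_m$. An element of $\cP_k$ is a
polynomial in $g_j$ whose coefficients are functions of the other $g_\ell$. We write
$\partial_j$ for the derivative with respect to $g_j$, so that
$\partial_j\xi=\ip{\xi}{b_m^j}$ for $\xi\in H_m$. The space $\cP_k$ is stable under
the shifts and under $\partial_j$.

\begin{lemma}\label{lem:bernstein}
For $k\ge1$ and $F\in\cP_k$,
\[
\|\nabla_jF\|+\|\partial_jF\|+\|\beta_{k-1}^jF\|\le C2^{-k}\|F\|.
\]
\end{lemma}

\begin{proof}
By independence, $F$ lies in the Hilbert tensor product
$\bigotimes_{m=k}^N(\R\oplus H_m)$ for some $N\ge k$. An operator on one factor keeps
its norm when tensored with the identity on the others. On $\R\oplus H_m$, each of the
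following has norm at most $C2^{-m}$:
\begin{itemize}
\item $T_j-1$, by the support of the Fourier transform;
\item $\partial_j$, since $|\ip{\xi}{b^j_m}|\le\|b_m^j\|\,\|\xi\|$;
\item multiplication by $b_m^j$, as a map into $L^2(\sigma(H_m))$, since
$\E\xi^4\le3(\E\xi^2)^2$ for a Gaussian variable $\xi$ of any mean.
\end{itemize}
On the tensor product, $T_j$ is the product of the unitary shifts of the factors, and
$\partial_j$ is the sum of the derivatives of the factors. Also
$\beta_{k-1}^j=\sum_{m=k}^Nb_m^j+\beta_N^j$, where $\beta_N^j$ is independent of $F$
and has norm $2^{-N}$. By the triangle inequality, each of the three norms is at most
$C\sum_{m\ge k}2^{-m}\|F\|$.
\end{proof}

\subsection{Construction and energy bound}

Define the effective diffusivities by
\[
\sigma_0:=\tfrac12,\qquad \sigma_k:=\sigma_{k-1}+s_k,\qquad
s_k:=\gamma_k/\sigma_{k-1}.
\]
Then $s_k\le C$ and $\sigma_k^2-\sigma_{k-1}^2=2\gamma_k+s_k^2\in[c,C]$. Hence
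\begin{equation}\label{eq:sigma}
\sigma_k\asymp\sqrt{k+1}.
\end{equation}

Fix an integer $K\ge1$. Starting from $f_K:=0$, define for $k=K,K-1,\dots,1$
\begin{equation}\label{eq:recursion}
f_{k-1}:=f_k+w_k,\qquad w_k:=\frac1{\sigma_{k-1}}\sum_i\psi_k^iv_k^i,\qquad
\text{where }v_k^i:=\delta_{i1}+\sD_if_k .
\end{equation}
Our test function is $f:=f_0=\sum_{k=1}^Kw_k$. One may think of $v_k$ as the gradient
of $x_1+f_k$, and of $w_k$ as the two-scale correction of $x_1+f_k$ due to the $k$th
shell.

By induction, $f_k\in\cP_{k+1}$ and $w_k\in\cP_k$. Let $\cF_k:=\sigma(H_m:m>k)$. This
$\sigma$-field is shift-invariant and independent of $H_k$, and $f_k$ is
$\cF_k$-measurable. Since $\ip{b_k^i}{\psi_k^j}=\gamma_k\delta_{ij}$, we have
\begin{equation}\label{eq:conditional}
\E[w_k\mid\cF_k]=0,\qquad \E[b_k^iw_k\mid\cF_k]=s_kv_k^i .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $a_k:=1+\|\nabla f_k\|^2$ and $\rho_k:=\sqrt{a_k}/\sigma_k$. For $1\le k\le K$,
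\[
\|w_k\|\le C2^k\rho_k,\qquad \|\nabla^2f_k\|\le C2^{-k}\rho_k,\qquad
\rho_k^2\le C\sigma_K\,k^{-3/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:conditional}, $\nabla_jw_k$ is orthogonal to $\nabla_jf_k$, so
\begin{equation}\label{eq:pythagoras}
a_{k-1}=a_k+\|\nabla w_k\|^2 .
\end{equation}
Thus $a_k$ and $\rho_k$ are non-increasing in $k$. Since $\E\,\sD_if_k=0$, we have
$\sum_i\|v_k^i\|^2\le a_k$. The first bound now follows from \eqref{eq:sizes},
\eqref{eq:sigma} and the independence of $\psi_k^i$ and $v_k^i$. Two applications of
Lemma~\ref{lem:bernstein} give the second:
\[
\|\nabla^2f_k\|\le\sum_{m=k+1}^K\|\nabla^2w_m\|
\le C\sum_{m=k+1}^K4^{-m}\,2^m\rho_m\le C2^{-k}\rho_k .
\]

For the third bound we estimate $\|\nabla w_k\|$ more precisely. Write
$\psi=\psi_k^i$, $v=v_k^i$ and $\bar F:=\frac12(F+T_jF)$. Then
$\nabla_j(\psi v)=\bar v\,\nabla_j\psi+\bar\psi\,\nabla_jv$. These two terms are
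orthogonal, by independence and because
$\ip{\bar\psi}{\nabla_j\psi}=\frac12(\|T_j\psi\|^2-\|\psi\|^2)=0$. Terms with
different $i$ are also orthogonal, because the spaces $H_k\cap H^i$ are mutually
orthogonal and independent of $\cF_k$. Since $\|\bar F\|\le\|F\|$, we obtain
\[
\sigma_{k-1}^2\|\nabla w_k\|^2
\le\sum_i\Big(\|\nabla\psi_k^i\|^2\|v_k^i\|^2+\|\psi_k^i\|^2\|\nabla v_k^i\|^2\Big)
\le\gamma_ka_k+C\rho_k^2 .
\]
Now $1+\gamma_k/\sigma_{k-1}^2=\sigma_k/\sigma_{k-1}$, and
$\rho_k^2/\sigma_{k-1}^2\le Ck^{-2}a_k$ by \eqref{eq:sigma}. So
\eqref{eq:pythagoras} yields
\[
\sigma_{k-1}a_{k-1}\le(1+Ck^{-2})\,\sigma_ka_k .
\]
As $a_K=1$ and $\prod_k(1+Ck^{-2})<\infty$, we get $\sigma_ka_k\le C\sigma_K$. Hence
$\rho_k^2\le C\sigma_K\sigma_k^{-3}\le C\sigma_Kk^{-3/2}$.
\end{proof}

\subsection{Estimate of the residual}

The next proposition collects everything we need to know about $f$.

\begin{proposition}\label{prop:corrector}
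We have
\begin{equation}\label{eq:fbounds}
\ip{g_1}{f}=\sigma_K-\tfrac12,\qquad \|f\|\le C2^K\sqrt{\sigma_K},\qquad
\|\partial_i^2f\|\le C\sqrt{\sigma_K}.
\end{equation}
Moreover, for every $U\in L^2(g)$,
\begin{equation}\label{eq:residual}
|\ip{U}{g_1+\cG f}|\le C\sqrt{\sigma_K}\,\|\nabla U\|+2^{-K}\|U\|.
\end{equation}
\end{proposition}

\begin{proof}
Given all the shells other than the $k$th, $w_k$ has mean zero. Hence
$\ip{g_1}{w_k}=\ip{b_k^1}{w_k}=s_k$ by \eqref{eq:conditional}, and summing over $k$
gives the identity in \eqref{eq:fbounds}. By Lemmas~\ref{lem:bernstein}
and~\ref{lem:energy}, $\|w_k\|\le C2^k\sqrt{\sigma_K}$ and
$\|\partial_i^2w_k\|\le C2^{-k}\sqrt{\sigma_K}$. Summing gives the two bounds.

To prove \eqref{eq:residual}, put $v_0^i:=\delta_{i1}+\sD_if$ and
\[
R_k:=\sigma_k\Delta f_k+\sum_i\beta_k^iv_k^i\qquad(0\le k\le K).
\]
Then $R_0=g_1+\cG f$ and $R_K=\beta_K^1$. We have $v_{k-1}^i=v_k^i+\sD_iw_k$ and
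$\beta_{k-1}^i=\beta_k^i-\Delta\psi_k^i$, and multiplication by $\beta_{k-1}^i$
commutes with $\sD_i$. Therefore
\begin{equation}\label{eq:step}
R_{k-1}-R_k=\sum_i\big[\Delta(\psi_k^iv_k^i)-v_k^i\Delta\psi_k^i\big]
+\sum_i\sD_i(\beta_{k-1}^iw_k)-s_k\Delta f_k .
\end{equation}
For the first sum we use the product rule
\[
\Delta(\psi v)-v\Delta\psi
=-\psi\Delta v-\sum_j\nabla_j^*\big((\psi+T_j\psi)\nabla_jv\big),
\]
both sides of which equal
$\sum_j\big[(T_j\psi)\nabla_jv+(T_j^{-1}\psi)\nabla_j^*v\big]$. The term $\psi\Delta v$
is also a divergence here: since $T_i$ fixes $\psi_k^i$, we have
$\psi_k^i\Delta v_k^i=\sD_i(\psi_k^i\Delta f_k)$. In the second sum of
\eqref{eq:step} we subtract and add
$\sD_i(s_kv_k^i)=s_k\sD_i^2f_k$, and we use $\sD_i^2=\Delta_i+\frac14\Delta_i^2$.
This cancels the term $-s_k\Delta f_k$ and leaves
\begin{equation}\label{eq:divergence}
R_{k-1}-R_k=\sum_i\sD_iY_k^i-\sum_j\nabla_j^*Z_k^j+\frac{s_k}4\sum_i\Delta_i^2f_k,
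\end{equation}
where
\[
Y_k^i:=\big(\beta_{k-1}^iw_k-s_kv_k^i\big)-\psi_k^i\Delta f_k,\qquad
Z_k^j:=\sum_i(\psi_k^i+T_j\psi_k^i)\,\nabla_j\sD_if_k .
\]

By \eqref{eq:conditional}, $s_kv_k^i=\E[\beta_{k-1}^iw_k\mid\cF_k]$. So $Y_k^i$ and
$Z_k^j$ have conditional mean zero given $\cF_k$. They are also
$\cF_{k-1}$-measurable, so each of the sequences $(Y_k^i)_k$ and $(Z_k^j)_k$ is
orthogonal. Subtracting a conditional mean does not increase the $L^2$ norm, and
$\psi_k^i$ and its shifts are independent of $\cF_k$. Hence, by \eqref{eq:sizes} and
Lemmas~\ref{lem:bernstein} and~\ref{lem:energy},
\[
\|Y_k^i\|+\|Z_k^j\|\le C2^{-k}\|w_k\|+C2^k\|\nabla^2f_k\|\le C\rho_k .
\]
It follows that
\[
\Big\|\sum_{k=1}^KY_k^i\Big\|^2+\Big\|\sum_{k=1}^KZ_k^j\Big\|^2
\le C\sigma_K\sum_{k\ge1}k^{-3/2}\le C\sigma_K .
\]
For the last term in \eqref{eq:divergence}, we have $s_k\le C$ and
\[
|\ip{U}{\Delta_i^2f_k}|\le2\|\nabla_iU\|\,\|\Delta_if_k\|
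\le C2^{-k}\sqrt{\sigma_K}\,\|\nabla U\|,
\]
which is summable in $k$. Now sum \eqref{eq:divergence} over $k$, pair with $U$, and
move $\sD_i$ and $\nabla_j^*$ onto $U$. We obtain
$|\ip{U}{R_0-R_K}|\le C\sqrt{\sigma_K}\,\|\nabla U\|$. Since $\|R_K\|=2^{-K}$, this
proves \eqref{eq:residual}.
\end{proof}

\section{Removal of the hard-core constraint}\label{sec:hardcore}

The products $\prod_{\ell\in A}\omega_\ell$, over finite sets $A$ of lines, form an
orthonormal basis of $L^2(\pi)$. The corresponding Gaussian products are orthonormal
as well. Hence
\[
J\prod_{\ell\in A}\omega_\ell:=\prod_{\ell\in A}g_\ell
\]
defines a linear isometry $J:L^2(\pi)\to L^2(g)$, which commutes with the shifts. It
fails to intertwine the two generators only because $\omega_i^2=1$ whereas
$g_i^2\ne1$. The defect is controlled by a second derivative.

\begin{lemma}\label{lem:transfer}
For all $u\in L^2(\pi)$ and $f\in\cP_1$,
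\[
|\ip{Ju}{\cG f}-\ip{JG^*u}{f}|\le\sum_i\|\nabla_iu\|\,\|\partial_i^2f\|.
\]
\end{lemma}

\begin{proof}
Since $g_i\sD_if=\sD_i(g_if)$ and $J$ commutes with the shifts,
\[
\ip{JG^*u}{f}-\ip{Ju}{\cG f}=\sum_i\ip{g_iJ(\sD_iu)-J(\omega_i\sD_iu)}{f}.
\]
Write $\sD_iu=A_i+\omega_iB_i$, where $A_i$ and $B_i$ do not depend on $\omega_i$.
Then $\|B_i\|\le\|\nabla_iu\|$, and
\[
g_iJ(\sD_iu)-J(\omega_i\sD_iu)=(g_iJA_i+g_i^2JB_i)-(g_iJA_i+JB_i)=(g_i^2-1)JB_i .
\]
As $JB_i$ does not depend on $g_i$, two Gaussian integrations by parts in $g_i$ give
$\ip{(g_i^2-1)JB_i}{f}=\ip{JB_i}{\partial_i^2f}$. The Cauchy--Schwarz inequality
finishes the proof.
\end{proof}

\section{Bounds for the mean squared displacement}\label{sec:msd}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove \eqref{eq:laplace}. Given $\lambda\in(0,e^{-2}]$, choose $K\ge1$ with
$4^{-K}\le\lambda<4^{1-K}$. Then $\sigma_K\asymp\sqrt{|\log\lambda|}$ by
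\eqref{eq:sigma}. Let $u$ and $h$ be as in \eqref{eq:u}, and let $f$ be as in
Proposition~\ref{prop:corrector}. Since $h=\ip{Ju}{g_1}$ and
$JG^*u=\lambda Ju-g_1$,
\[
h-\ip{g_1}{f}
=\ip{Ju}{g_1+\cG f}+\big[\ip{JG^*u}{f}-\ip{Ju}{\cG f}\big]-\lambda\ip{Ju}{f}.
\]
We bound the first term by \eqref{eq:residual}, the second by
Lemma~\ref{lem:transfer} and \eqref{eq:fbounds}, and the third by \eqref{eq:fbounds}.
Using $2^{-K}\le\sqrt\lambda$, $\lambda2^K\le2\sqrt\lambda$ and
Lemma~\ref{lem:resolvent}, we find
\begin{equation}\label{eq:key}
\big|h-(\sigma_K-\tfrac12)\big|
\le C\sqrt{\sigma_K}\,\big(\|\nabla u\|+\sqrt\lambda\,\|u\|\big)
\le C\sqrt{\sigma_Kh}.
\end{equation}
Put $y:=\sqrt{h/\sigma_K}$. Since $\sigma_K\ge\sigma_1>\frac12$, we have
$c\le1-1/(2\sigma_K)\le1$. So \eqref{eq:key} gives both $y^2\le1+Cy$ and
$c\le y^2+Cy$. Thus $y$ is bounded above and below by positive constants, that is,
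$h\asymp\sigma_K$. As $\lambda^2D(\lambda)=3+6h$, this proves \eqref{eq:laplace}.

We turn to \eqref{eq:realtime}. The function $\sqrt V$ is subadditive, because $X$ has
stationary increments. Let $t\ge e^2$. The upper bound is standard (compare
\cite{QV}): averaging $V(t)\le2V(s)+2V(t-s)$ over $s\in[0,t]$ gives
\[
V(t)\le\frac4t\int_0^tV(s)\rmd s\le\frac{4e}t\,D(1/t)\le Ct\sqrt{\log t}.
\]
Since $V$ is bounded on $[0,e^2]$, it follows that $V(r)\le Ct\sqrt{\log t}$ for all
$r\le t$.

For the lower bound, write any $s\ge0$ as $nt+r$ with $n$ an integer and $0\le r<t$.
Subadditivity gives
\[
V(s)\le2n^2V(t)+2V(r)\le2(s/t)^2V(t)+Ct\sqrt{\log t}.
\]
Let $M\ge1$ and take the Laplace transform in $s$ at $\lambda=1/(Mt)$. By
\eqref{eq:laplace},
\[
c\sqrt{\log t}\le\lambda^2D(\lambda)\le\frac{4M\,V(t)}t+\frac CM\sqrt{\log t},
\]
where $c$ and $C$ do not depend on $M$. Choosing $M=\max\{1,2C/c\}$ gives
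$V(t)\ge\frac{c}{8M}\,t\sqrt{\log t}$.
\end{proof}

\end{document}
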